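\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathbf{i}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{Finiteness of central configurations for Newtonian gravitation
on odd-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ bodies on the sphere $\bS^n$ that attract each other with the
Newtonian potential, that is, with the Green function of the Laplace--Beltrami
operator. For odd $n\geqslant3$, in particular for $\bS^3$, we prove that the
number of non-congruent relative equilibria with a given angular velocity,
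moment of inertia or angular momentum is finite. This holds for every $N$ and
for all positive masses, with a bound that depends only on $N$ and $n$. Thus
the Wintner--Smale finiteness question has a positive answer for this system.

The result extends to spherical space forms. On spheres and hyperbolic spaces
of even dimension we prove finiteness for every $N$ and almost all masses.
\end{abstract}

\section{Introduction}

A relative equilibrium of $N$ gravitating bodies is a motion in which the whole
system is carried by a one-parameter group of isometries. In the Euclidean
plane such motions are generated by central configurations. The question whether
their number, up to similarity, is finite for all positive masses goes back to
Chazy \cite{Ch} and Wintner \cite{Wi}. It is the sixth problem in the list of
Smale \cite{Sm}.

Hampton and Moeckel \cite{HM} proved finiteness for four bodies. Albouy and
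Kaloshin \cite{AK} proved it for five bodies in the plane, apart from a set of
masses of codimension two. Hampton and Jensen \cite{HJ} treated five bodies in
space with generic masses. Roberts \cite{Rob} found a continuum of central
configurations of five bodies, one of which has a negative mass. A general
proof therefore has to use the signs of the masses.

Relative equilibria on spheres and hyperbolic spaces were studied in many
papers, see \cite{DPS,BGMM} and the references in \cite{BBJP}. Diacu, Stoica
and Zhu \cite{DSZ} defined central configurations in $\bS^3$ and $\bH^3$ and
carried the Wintner--Smale question over to these spaces, see also \cite{Zh}.
We know of no space of dimension greater than one, flat or curved, in which
finiteness for the Newtonian interaction has been proved for all $N$ and all
positive masses.

Two potentials on $\bS^3$ are used as analogs of $1/r$. Let $\rho$ denote the
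distance. The function $\cot\rho$, which is the potential of \cite{DPS,DSZ,Zh},
is singular at both $\rho=0$ and $\rho=\pi$. It is the field of a positive mass
together with an opposite mass at the antipodal point. The field of a single
mass, found from the Poisson equation with the mean density subtracted, is
proportional to $(\pi-\rho)\cot\rho$. It is the potential of Newtonian
gravitation in a closed spherical universe \cite{VR}, and it defines the Green
energy of point configurations \cite{BCC}. In the present paper the Newtonian
potential always means this Green function. Our results do not cover the
cotangent potential or the original Euclidean problem.

We answer the finiteness question for the Newtonian potential on $\bS^3$, and on
every sphere of odd dimension $n\geqslant3$, without restrictions on $N$ or on
the positive masses. The same argument applies to all quotients of these
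spheres. In even dimensions it gives finiteness for almost all masses, for both
signs of the curvature.

The proof uses the fact that $\rho$ is the logarithm of an algebraic function of
the coordinates. Along a curve of relative equilibria we obtain a linear
relation between the defects of the chain rule for these logarithms. We analyze
this relation by the method of Ax \cite{Ax}, see also \cite{Ros};
lemma~\ref{lemAx} below is a form of his argument. It turns the relation into an
algebraic identity, which we evaluate at a complex point at infinity. The
passage to such a point by means of Puiseux series is familiar from
\cite{HM,HJ}. In our case the result is a vanishing sum of positive numbers, so
that no enumeration of cases is needed.

\section{Notations}\label{secNot}

Let $n\geqslant2$, $\varepsilon=\pm1$ and
$$
\langle x,x'\rangle=x_0x_0'+\varepsilon(x_1x_1'+\dots+x_nx_n'),
\qquad x,x'\in\R^{n+1}.
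$$
The quadric $\langle q,q\rangle=1$ with the metric
$(\cdot,\cdot)=\varepsilon\langle\cdot,\cdot\rangle$ is the sphere $\bS^n$ for
$\varepsilon=1$. For $\varepsilon=-1$ its upper sheet is the hyperbolic space
$\bH^n$. The Lie algebra $\mathfrak g$ of the isometry group acts in $\R^{n+1}$
by matrices.

Consider bodies with masses $m_i>0$ at distinct points $q_i$, $i=1,\dots,N$.
Let $\rho_{ij}$ be their mutual distances. Then
$c_{ij}:=\langle q_i,q_j\rangle$ equals $\cos\rho_{ij}$ or $\cosh\rho_{ij}$.
Two configurations are congruent if and only if they have the same matrix
$(c_{ij})$.

Up to an additive constant and the choice of units, the Newtonian potential $G$
is defined by
\begin{equation}\label{Green}
G'(\rho)=-\frac1{\sin^{n-1}\rho}\int_\rho^\pi\sin^{n-1}\sigma\,d\sigma
\quad\text{on }\bS^n,\qquad
G'(\rho)=-\frac1{\sinh^{n-1}\rho}\quad\text{on }\bH^n.
\end{equation}
Indeed, $G$ has the singularity of a fundamental solution at $\rho=0$. Away from
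this point $\Delta G=1$ on $\bS^n$ and $\Delta G=0$ on $\bH^n$. We write
$G(\rho)=g(c)$, where $c=\cos\rho\in J:=[-1,1)$ for the sphere and
$c=\cosh\rho\in J:=(1,\infty)$ for the hyperbolic space. The function $g$ is
analytic in the interior of $J$ and continuously differentiable on $J$; for the
sphere $g'(-1)=1/n$. In particular, antipodal positions of bodies are allowed.

The equations of motion are
$$
m_i\nabla_{\dot q_i}\dot q_i=\grad_iU,\qquad U=\sum_{i<j}m_im_jg(c_{ij}).
$$
A {\it relative equilibrium} with the angular velocity $\xi\in\mathfrak g$ is a
configuration $q=(q_1,\dots,q_N)$ such that $\exp(t\xi)q$ is a solution. Every
Killing vector field $X$ satisfies $\nabla_XX=-\frac12\grad(X,X)$. Hence $q$ is
such a configuration if and only if it is a critical point of $U+\frac12I_\xi$,
where
$$
I_\xi(q)=\sum_{i=1}^Nm_i(\xi q_i,\xi q_i)
$$
is the moment of inertia.

Curved spaces have no similarity transformations, so some quantity has to be
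fixed before relative equilibria are counted. We consider three problems. Each
of them asks for the critical points $(q,y)$ of a function $U(q)+W_0(q,y)$,
where $y$ is a set of auxiliary variables.
\begin{enumerate}
\item[(A)] The angular velocity $\xi$ is given. Here $W_0=\frac12I_\xi$ and
there are no auxiliary variables. The case $\xi=0$ corresponds to equilibria.
\item[(B)] An element $\xi$ and the value $I_0$ of $I_\xi$ are given, and
$\grad U$ must be a multiple of $\grad I_\xi$. Here $W_0=y(I_\xi-I_0)$,
$y\in\R$. If $n=3$ and $\xi$ generates the rotations of a coordinate plane, this
is the equation of {\it central configurations} in the sense of \cite{DSZ}.
\item[(C)] The angular momentum $\beta\in\mathfrak g^*$ is given. Here
$y=\xi\in\mathfrak g$ and $W_0=\frac12I_\xi-\beta(\xi)$. Differentiation in
$\xi$ gives the required condition $\sum_im_i(\xi q_i,\eta q_i)=\beta(\eta)$
for all $\eta\in\mathfrak g$.
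\end{enumerate}

Now regard the $q_i$ as free vectors of $\R^{n+1}$, introduce Lagrange
multipliers $\nu_i$ and put
$$
x=(q,y,\nu)\in\R^l,\qquad
W(x)=W_0(q,y)+\sum_i\nu_i\bigl(\langle q_i,q_i\rangle-1\bigr).
$$
In each of the three problems every solution satisfies a system of the form
\begin{equation}\label{crit}
\sum_{e\in E}\mu_e\,g'(c_e(x))\frac{\partial c_e}{\partial x_\alpha}
+\frac{\partial W}{\partial x_\alpha}=0,\quad\alpha=1,\dots,l;
\qquad c_e(x)\in J,\quad e\in E.
\end{equation}
Here $E$ is a finite set, $\mu_e$ are positive numbers, and $c_e$ and $W$ are
real polynomials. For problems (A)--(C) the set $E$ consists of the pairs $i<j$,
and $\mu_{ij}=m_im_j$. Below we study the general system (\ref{crit}).

\section{Logarithmic forms of Newtonian potentials}

We shall find, in the interior of $J$, complex-valued analytic functions
$f(c)\ne0$ and $\theta(c)$ such that
\begin{equation}\label{form}
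g=A(f)\,\theta+B(f),\qquad c=C(f),\qquad
\frac{d\theta}{dc}=\frac1f\frac{df}{dc},
\end{equation}
where $A,B,C$ are rational functions with complex coefficients. Differentiation
of (\ref{form}) gives the identity
\begin{equation}\label{formder}
g'(c)\,C'(f)=\frac{A(f)}f+A'(f)\,\theta+B'(f).
\end{equation}

\subsection{Spheres of odd dimension}

Let $n=2k+1$, $k\geqslant1$. Repeated use of the formula
$$
\int_\rho^\pi\sin^{2j}\sigma\,d\sigma=\frac{\sin^{2j-1}\rho\cos\rho}{2j}
+\frac{2j-1}{2j}\int_\rho^\pi\sin^{2j-2}\sigma\,d\sigma
$$
yields
$$
\int_\rho^\pi\sin^{2k}\sigma\,d\sigma
=\kappa(\pi-\rho)+\cos\rho\sum_{j=1}^kb_j\sin^{2j-1}\rho,\qquad
\kappa=\frac{(2k-1)!!}{(2k)!!},\quad b_k=\frac1{2k},
$$
with constant $b_j$. Put $u=\cot\rho$. Then $du/d\rho=-(1+u^2)$, and
(\ref{Green}) becomes
$$
G'(\rho)=-\kappa(\pi-\rho)(1+u^2)^k-u\sum_{j=1}^kb_j(1+u^2)^{k-j}.
$$
Consider the odd polynomial $P(u)=\kappa\int_0^u(1+v^2)^{k-1}dv$. Its value at
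the imaginary unit $\ii$ is
\begin{equation}\label{Pi}
P(\ii)=\ii\kappa\int_0^1(1-v^2)^{k-1}dv
=\ii\kappa\,\frac{(2k-2)!!}{(2k-1)!!}=\frac{\ii}{2k}.
\end{equation}
We have
$$
\frac d{d\rho}\bigl(G-(\pi-\rho)P(u)\bigr)
=P(u)-u\sum_{j=1}^kb_j(1+u^2)^{k-j}.
$$
By (\ref{Pi}) the polynomial on the right vanishes at $u=\pm\ii$. So it equals
$-(1+u^2)Q'(u)$ for some polynomial $Q$. With a suitable constant term in $Q$ we
obtain
$$
G(\rho)=(\pi-\rho)P(\cot\rho)+Q(\cot\rho).
$$
For $n=3$ this is $\frac12(\pi-\rho)\cot\rho$ plus a constant.

Put $f=e^{\ii\rho}$ and $\theta=\ii(\rho-\pi)$. Then
$$
\pi-\rho=\ii\theta,\qquad c=\frac12\left(f+\frac1f\right),\qquad
\cot\rho=\ii\,\frac{f^2+1}{f^2-1}.
$$
Thus (\ref{form}) holds with $A(f)=\ii P\bigl(\ii(f^2+1)/(f^2-1)\bigr)$. This
rational function is finite at $f=0$ and at $f=\infty$. By (\ref{Pi}) its values
there are
\begin{equation}\label{signs}
A(0)=\frac1{n-1},\qquad A(\infty)=-\frac1{n-1}.
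\end{equation}
The opposite signs in (\ref{signs}) will allow us to use the positivity of the
masses.

\subsection{Spaces of even dimension}\label{secEvenPot}

Let $n=2k$. For the sphere, formula (\ref{Green}) gives
$$
g'(c)=(1-c^2)^{-k}\int_{-1}^c(1-v^2)^{k-1}dv.
$$
This rational function has its only pole at $c=1$ and is asymptotic to
$-1/((n-1)c)$ at infinity. Its residue is therefore $-1/(n-1)$. So (\ref{form})
holds with $f=1-c$, $\theta=\ln f$ and $A=-1/(n-1)$.

For the hyperbolic space $g'(c)=-(c^2-1)^{-k}$. The residues of this function at
$c=1$ and $c=-1$ are opposite, and the first one is
$$
A=-2^{1-2k}\binom{-k}{k-1}\ne0.
$$
So (\ref{form}) holds with this $A$ and with $f=(c-1)/(c+1)$, $\theta=\ln f$.

In both cases $g'$ is rational and $A$ is a nonzero constant.

\section{Linear relations between logarithms}

Let $L$ be the field of germs of meromorphic functions of a variable $s$ at the
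point $s=0$. By a {\it derivation} of a field containing $\C$ we mean a
$\C$-linear map of this field to itself that satisfies the Leibniz rule. No
continuity is assumed. The operator $D=d/ds$ is a derivation of $L$ with the
kernel $\C$. An arbitrary derivation obeys the chain rule for rational
functions, but in general not for the logarithm.

We use three standard facts on fields of characteristic zero.
\begin{enumerate}
\item A derivation of a subfield extends to the whole field. On an algebraic
extension it is determined uniquely, even if its values are allowed to lie in a
larger field \cite[Ch.~VIII]{La}.
\item Elements of $L$ that are linearly independent over $\C$ have a nonzero
Wronskian with respect to $D$.
\item Let $\Bbbk$ be the algebraic closure of a field $\Bbbk_0$. Every finite
extension of the field $\Bbbk_0(z)$ of rational functions embeds over $\Bbbk_0$
into the field $\Bbbk((t))$ of formal Laurent series in such a way that $z=t^p$
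for some integer $p\geqslant1$. This is the Newton--Puiseux theorem.
\end{enumerate}
The order of a nonzero Laurent series $f$ in $t$ is denoted by $\ord f$.

The next lemma is contained in the method of \cite{Ax,Ros}. We prove it in the
form that we need.

\begin{lemma}\label{lemAx}
Let $a_e,\theta_e$ and $f_e\ne0$, where $e$ runs over a finite set, be elements
of $L$ such that $D\theta_e=Df_e/f_e$. Suppose that some $f_e$ is not constant
and that
\begin{equation}\label{rel}
\sum_ea_e\left(\partial\theta_e-\frac{\partial f_e}{f_e}\right)=0
\end{equation}
for every derivation $\partial$ of $L$. Let $K$ be the subfield of $L$ generated
over $\C$ by all $f_e$ and $\theta_e$. Then there are a field $\Bbbk\supset\C$
and an embedding $K\subset\Bbbk((t))$ over $\C$ such that the integers
$n_e=\ord f_e$ are not all zero and
\begin{equation}\label{relint}
\sum_en_ea_e=0.
\end{equation}
\end{lemma}

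\begin{proof}
Put $\omega_e(\partial)=\partial\theta_e-\partial f_e/f_e$. The commutator
$[D,\partial]$ is again a derivation, and
$$
D\left(\frac{\partial f_e}{f_e}\right)-\partial\left(\frac{Df_e}{f_e}\right)
=\frac{[D,\partial]f_e}{f_e}.
$$
Since $\omega_e(D)=0$, it follows that
$D\omega_e(\partial)=\omega_e([D,\partial])$. Apply $D$ to (\ref{rel}) and
subtract the relation (\ref{rel}) for the derivation $[D,\partial]$. The result
is (\ref{rel}) with $Da_e$ in place of $a_e$. By induction,
\begin{equation}\label{relj}
\sum_e(D^ja_e)\,\omega_e(\partial)=0,\qquad j=0,1,2,\dots,
\end{equation}
for every derivation $\partial$.

Let $h_1,\dots,h_r$ be a basis of the $\C$-linear span of the elements $a_e$,
and write $a_e=\sum_\lambda\gamma_{e\lambda}h_\lambda$ with
$\gamma_{e\lambda}\in\C$. The Wronskian of $h_1,\dots,h_r$ is nonzero. Therefore
equations (\ref{relj}) with $j<r$ imply that
\begin{equation}\label{relconst}
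\sum_e\gamma_{e\lambda}\,\omega_e(\partial)=0,\qquad\lambda=1,\dots,r,
\end{equation}
for every derivation $\partial$ of $L$. By fact 1 the same is true for every
derivation of $K$.

Let $z_1$ be a nonconstant element among the $f_e$. It is transcendental over
$\C$, so it can be completed to a transcendence basis $z_1,\dots,z_d$ of $K$.
Apply fact 3 with $\Bbbk_0=\C(z_2,\dots,z_d)$. We get an embedding
$K\subset\Bbbk((t))$ with $z_1=t^p$. In particular, one of the integers $n_e$
equals $p\ne0$.

Let $\partial$ be the derivation of $K$ that extends $\partial/\partial z_1$.
The operators $\partial$ and $p^{-1}t^{1-p}\,d/dt$ agree on
$\C(z_1,\dots,z_d)$. By fact 1 they agree on $K$. Hence (\ref{relconst}) gives
$$
\sum_e\gamma_{e\lambda}
\left(\frac{d\theta_e}{dt}-\frac1{f_e}\frac{df_e}{dt}\right)=0
$$
in $\Bbbk((t))$. The coefficient of $t^{-1}$ is zero in the series
$d\theta_e/dt$ and equals $n_e$ in the series $f_e^{-1}df_e/dt$. Thus
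$\sum_e\gamma_{e\lambda}n_e=0$ for each $\lambda$. Multiplying by $h_\lambda$
and summing over $\lambda$, we obtain (\ref{relint}).
\end{proof}

\section{Curves of relative equilibria}\label{secCurves}

In this section the space is $\bS^n$ with any $n\geqslant2$, or $\bH^n$ with an
even $n$, so that representation (\ref{form}) is available.

We need some properties of the sets definable in the structure $\R_{\rm an}$,
also called globally subanalytic sets. These are the sets obtained by Boolean
operations, products and projections from semialgebraic sets and from graphs of
analytic functions restricted to compact cubes. We call them simply definable.
The following is known \cite{vdD,DM}.
\begin{enumerate}
\item[(i)] Every definable set is a finite union of connected real-analytic
submanifolds.
\item[(ii)] If $Z\subset\R^a\times\R^b$ is definable and all fibers of the
projection $Z\to\R^a$ are finite, then their cardinalities are bounded.
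\end{enumerate}

For even $n$ the function $g'$ is rational. For odd $n$ it is a rational
expression in $c$, $\sqrt{1-c^2}$ and $\arccos c$ on $(-1,1)$. The graph
$\{(\cos\rho,\rho):0\leqslant\rho\leqslant\pi\}$ of the arccosine is definable.
Hence the set of solutions of (\ref{crit}) is definable. This remains true if
the numbers $\mu_e$ and the coefficients of the polynomials are included among
the variables.

\begin{lemma}\label{lemCurve}
Suppose that the vector $(c_e(x))_{e\in E}$ takes infinitely many values on the
solutions of (\ref{crit}). Then there are a subset $E'\subset E$, a field
$\Bbbk\supset\C$ and series $f_e\in\Bbbk((t))\setminus\C$, $e\in E'$, such that
the integers $n_e=\ord f_e$ are not all zero and
\begin{equation}\label{key}
\sum_{e\in E'}\mu_en_eA(f_e)=0.
\end{equation}
\end{lemma}

\begin{proof}
By (i), some $c_e$ is not constant on a connected analytic manifold of
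solutions. So there is a real-analytic arc $x(s)$ of solutions along which this
function is not constant. Let $E'$ be the set of all $e$ such that $c_e(x(s))$
is not constant. On the sphere each of these functions takes the value $-1$ only
at isolated points. After a shift of the parameter we may therefore assume that
$c_e(x(0))$ lies in the interior of $J$ for all $e\in E'$.

We regard $x_\alpha$, $W$, $c_e$, $g(c_e)$ and $g'(c_e)$, taken along the arc,
as elements of $L$. For $e\notin E'$ the last three of them are constants. For
$e\in E'$ put $f_e=f(c_e)$ and $\theta_e=\theta(c_e)$. By (\ref{form}) we have
$D\theta_e=Df_e/f_e$. Moreover $f_e$ is not constant, because $c_e=C(f_e)$.

Let $\partial$ be any derivation of $L$. Multiply equation (\ref{crit}) by the
element $\partial(x_\alpha)$ and sum over $\alpha$. The chain rule applies to
the polynomials $c_e$ and $W$, and we get
\begin{equation}\label{first}
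\sum_{e\in E'}\mu_e\,g'(c_e)\,\partial c_e+\partial W=0.
\end{equation}
For $\partial=D$ the chain rule applies also to $g$. Then (\ref{first}) says
that $\sum_{e\in E'}\mu_eg(c_e)+W$ is constant along the arc. Every derivation
annihilates constants, so
\begin{equation}\label{second}
\sum_{e\in E'}\mu_e\,\partial\bigl(g(c_e)\bigr)+\partial W=0
\end{equation}
for every $\partial$.

By (\ref{form}) and (\ref{formder}),
\begin{align*}
\partial\bigl(g(c_e)\bigr)&=A(f_e)\,\partial\theta_e
+\bigl(A'(f_e)\theta_e+B'(f_e)\bigr)\partial f_e,\\
g'(c_e)\,\partial c_e&=A(f_e)\frac{\partial f_e}{f_e}
+\bigl(A'(f_e)\theta_e+B'(f_e)\bigr)\partial f_e.
\end{align*}
Subtracting (\ref{first}) from (\ref{second}), we find that
$$
\sum_{e\in E'}\mu_eA(f_e)
\left(\partial\theta_e-\frac{\partial f_e}{f_e}\right)=0
$$
for every derivation $\partial$. Now apply lemma~\ref{lemAx} with
$a_e=\mu_eA(f_e)$. These elements lie in $K$, so (\ref{relint}) holds in
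$\Bbbk((t))$. This is (\ref{key}).
\end{proof}

\section{Finiteness theorems}

\subsection{Spheres of odd dimension}

\begin{theorem}\label{thGeneral}
Let $g$ be the Newtonian potential of the sphere $\bS^n$, where $n\geqslant3$ is
odd. For any positive numbers $\mu_e$ and any real polynomials $c_e$ and $W$,
the vector $(c_e(x))_{e\in E}$ takes only finitely many values on the solutions
of (\ref{crit}).
\end{theorem}

\begin{proof}
Suppose the contrary and consider relation (\ref{key}). Only the terms with
$n_e\ne0$ contribute to it. If $n_e>0$, then $A(f_e)$ is a power series in $t$
with the constant term $A(0)$. If $n_e<0$, it is a power series with the
constant term $A(\infty)$. By (\ref{signs}), the constant term of (\ref{key}) is
$$
\frac1{n-1}\sum_{e\in E'}\mu_e|n_e|=0.
$$
This is impossible, since all $\mu_e$ are positive and some $n_e$ is not zero.
\end{proof}

\begin{theorem}\label{thMain}
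Let $n\geqslant3$ be odd and $N\geqslant2$. There is a number $M(N,n)$ with the
following property. For all positive masses $m_1,\dots,m_N$ and all values of
the given quantities, each of the problems {\rm (A), (B), (C)} for the Newtonian
potential on $\bS^n$ has at most $M(N,n)$ pairwise non-congruent solutions $q$.
\end{theorem}

\begin{proof}
Each problem has the form (\ref{crit}) with $\mu_{ij}=m_im_j>0$. By
theorem~\ref{thGeneral} the matrix $(c_{ij})$ takes finitely many values on its
solutions. These matrices correspond to congruence classes.

Let $Z$ be the set of pairs consisting of the data of the problem (the masses
and the given quantities) and the matrix $(c_{ij})$ of some solution with these
data. The set $Z$ is definable, and its projection to the space of data has
finite fibers. By (ii) their cardinalities are bounded.
\end{proof}

Problem (A) always has a solution, because the function $U+\frac12I_\xi$ tends
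to $+\infty$ at collisions and so attains its minimum. For $\xi=0$ and equal
masses, theorem~\ref{thMain} says that the Green energy of $N$ points on $\bS^n$
has finitely many critical configurations up to isometries.

Now let $\Gamma\subset\Or(n+1)$ be a finite group that acts freely on $\bS^n$.
The Green function of the space form $\bS^n/\Gamma$ is the sum of the functions
$G$ over the images of the source. In terms of lifts $q_i\in\bS^n$ of the bodies
the force function is
$$
U_\Gamma=\sum_{i<j}\sum_{\gamma\in\Gamma}m_im_j\,
g(\langle q_i,\gamma q_j\rangle).
$$
One may also add to it the interaction
$\frac12\sum_i\sum_{\gamma\ne1}m_i^2g(\langle q_i,\gamma q_i\rangle)$ of each
body with its own images. Killing vector fields on $\bS^n/\Gamma$ correspond to
the matrices $\xi\in\mathfrak{so}(n+1)$ that commute with $\Gamma$. With either
force function, problems (A)--(C) again have the form (\ref{crit}) with positive
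weights, the polynomials $c_e$ being $\langle q_i,\gamma q_j\rangle$. The
distance between two bodies is
$\min_\gamma\arccos\langle q_i,\gamma q_j\rangle$. Theorem~\ref{thGeneral} gives
the following statement.

\begin{corollary}
On a spherical space form of odd dimension $n\geqslant3$, for every $N$ and all
positive masses, the mutual distances of the bodies take finitely many values on
the solutions of each of the problems {\rm (A), (B), (C)}.
\end{corollary}

\subsection{The sphere $\bS^3$}

In dimension three one can also count the positions of a configuration relative
to the planes of rotation. An element $\xi\in\mathfrak{so}(4)$ rotates two
orthogonal planes with frequencies $\omega_1$ and $\omega_2$. If
$\omega_1^2=\omega_2^2$, then $I_\xi$ is constant and problem (A) is invariant
under the whole group $\Or(4)$. Theorem~\ref{thMain} already counts the orbits
of this group. In the remaining case we count orbits of the torus
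$\SO(2)\times\SO(2)$ of rotations of the two planes.

\begin{theorem}\label{thS3}
Let $\xi\in\mathfrak{so}(4)$ and $\omega_1^2\ne\omega_2^2$. For all positive
masses the relative equilibria on $\bS^3$ with the angular velocity $\xi$ form
at most $2^{N+2}M(N,3)$ orbits of the group $\SO(2)\times\SO(2)$.
\end{theorem}

\begin{proof}
Let $\Pi$ be the orthogonal projector onto the first plane. Put
$p_{ij}=\langle\Pi q_i,q_j\rangle$ and $\delta=\omega_1^2-\omega_2^2$. Then
$I_\xi=\sum_im_i(\omega_2^2+\delta p_{ii})$, and the equations of a relative
equilibrium are
\begin{equation}\label{eqS3}
\Pi q_i-p_{ii}q_i=v_i,\qquad
v_i:=-\frac1\delta\sum_{j\ne i}m_jg'(c_{ij})(q_j-c_{ij}q_i).
\end{equation}
Fix one of the at most $M(N,3)$ possible matrices $(c_{ij})$. It determines the
numbers $\langle v_i,v_i\rangle$ and $\langle v_i,q_j\rangle$. From (\ref{eqS3})
we get
$$
p_{ii}-p_{ii}^2=\langle v_i,v_i\rangle,\qquad
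p_{ij}=p_{ii}c_{ij}+\langle v_i,q_j\rangle.
$$
So there are at most $2^N$ possible matrices $(p_{ij})$. The matrices $(p_{ij})$
and $(c_{ij}-p_{ij})$ are the Gram matrices of the projections of the vectors
$q_i$ to the two planes. They determine the configuration up to the group
$\Or(2)\times\Or(2)$, in which $\SO(2)\times\SO(2)$ has index four.
\end{proof}

\begin{remark}
In problem {\rm (B)} congruence cannot be replaced by equivalence under
$\SO(2)\times\SO(2)$. Let $\xi$ rotate the plane of the first two coordinates
with unit frequency, and put two equal masses $m$ at
$$
q_1=(\cos\varphi,0,\sin\varphi,0),\qquad q_2=(-\sin\varphi,0,\cos\varphi,0),
\qquad 0<\varphi<\pi/2.
$$
All these configurations solve problem {\rm (B)} with $I_0=m$, the multiplier
being given by $y\sin2\varphi=mg'(0)$. They are congruent, but they lie on
different orbits of the torus. These are the right-angled relative equilibria
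of \cite{BGMM}.
\end{remark}

\subsection{Spaces of even dimension}

For even $n$ the function $A$ is constant, so the signs of the integers $n_e$
remain in relation (\ref{key}). We obtain a weaker statement.

\begin{theorem}\label{thEven}
Let $n$ be even and $N\geqslant2$. Suppose that the products $m_im_j$, $i<j$,
are linearly independent over $\mathbb Q$; this holds for almost all masses.
Then, for all values of the given quantities, each of the problems
{\rm (A), (B), (C)} for the Newtonian potential on $\bS^n$ or $\bH^n$ has
finitely many pairwise non-congruent solutions. Their number is bounded in terms
of $N$ and $n$.
\end{theorem}

\begin{proof}
By section~\ref{secEvenPot} the function $A$ is a nonzero constant. If there
were infinitely many congruence classes, lemma~\ref{lemCurve} would give a
relation $\sum_{i<j}n_{ij}m_im_j=0$ with integers $n_{ij}$ that are not all
zero. This contradicts the assumption. The masses that satisfy some relation of
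this kind lie in a countable union of quadrics, which has measure zero.

The set $Z$ from the proof of theorem~\ref{thMain} is now semialgebraic. The
data over which its fiber is finite also form a semialgebraic set. Property (ii),
applied over this set, gives the bound.
\end{proof}

\section{Conclusion}

We have shown that Newtonian gravitation on $\bS^3$, and on every sphere of odd
dimension $n\geqslant3$, has finitely many non-congruent central configurations
with a given moment of inertia, for any number of bodies and any positive
masses. Two properties of the potential were used. It is linear in the logarithm
$\theta$ with rational coefficients, and the coefficient $A(f)$ of this
logarithm takes real values of opposite signs at $f=0$ and $f=\infty$. Since $W$
in theorem~\ref{thGeneral} is an arbitrary polynomial, finiteness persists in
any external field with a polynomial potential.

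The potential $(1-\epsilon\rho)\cot\rho$ has the same two properties for every
real $\epsilon\ne0$, and the proofs apply to it without change. The Newtonian
potential of $\bS^3$ corresponds to $\epsilon=1/\pi$. For $\epsilon=0$ the
logarithm disappears and relation (\ref{key}) becomes trivial. The same happens
for the potentials $\coth\rho$ on $\bH^3$ and $1/r$ on $\R^3$. The last one is
the limit of the Newtonian potentials on spheres of growing radius, and our
bound does not depend on the radius. However, a limit of functions with finitely
many critical points may have a continuum of them, so Smale's Euclidean problem
does not follow from our results.

We also do not know whether the condition on the masses in theorem~\ref{thEven}
can be dropped.

\end{document}
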